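\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty,palatino}

\def\mf#1{\mathfrak{#1}}
\def\mc#1{\mathcal{#1}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\V{\mathbb{V}}
\def\LL{\mathbb{L}}
\def\hat{\widehat}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ad}{Ad}
\def\IC{\mathrm{IC}}
\def\PC{\mathrm{Pr}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\sectionfont{\center\sc\normalsize}
\subsectionfont{\bf\normalsize}
\numberwithin{equation}{subsection}

\begin{document}

\begin{center}\large\sc
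On the local intertwining relation for Arthur parameters of quasi-split real reductive groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a quasi-split connected reductive $\R$-group, $M$ a Levi subgroup, and $\psi$ an Arthur parameter for $M$. We determine the normalized self-intertwining operators of the representations induced from the Adams--Barbasch--Vogan packet of $\psi$: they are given by the action of the centralizer of $\psi$ on the packet for $G$. This is Arthur's local intertwining relation for these packets, with no restriction on the type of $G$ or on $\psi$. Its statement requires Whittaker normalized packets for disconnected groups, which we construct microlocally. We prove the relation for the disconnected groups $G\rtimes A$ as well.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General discussion}

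Let $G$ be a quasi-split connected reductive $\R$-group, and let $\psi:W_\R\times\mathrm{SL}_2(\C)\to{^LG}$ be an Arthur parameter with centralizer $S_\psi\subset\hat G$. The conjectures of \cite{Art89} attach to $\psi$ finitely many irreducible representations $\pi$ of $G(\R)$, and to each of them a representation $\rho_\pi$ of $\pi_0(S_\psi)$. We collect them into a representation
\[ \Pi_\psi^G=\bigoplus_\pi\pi\boxtimes\rho_\pi^\vee \]
of $G(\R)\times S_\psi$. Arthur predicted that these packets satisfy endoscopic character identities, that their members are unitary, and that they govern the normalized intertwining operators. Adams, Barbasch, and Vogan \cite{ABV} constructed the packets by microlocal geometry and proved the character identities. Adams, Ionov, Mason-Brown, and Vogan \cite{AIMV} have completed the proof of unitarity.

This paper concerns the third prediction, the \emph{local intertwining relation} of \cite[\S7]{Art89} and \cite[\S2.4]{Art13}. Suppose that $\psi$ factors through $^LM$, where $M$ is the Levi factor of a parabolic subgroup $P$. An element $u\in S_\psi$ that normalizes $^LM$ gives a Weyl element, and hence a normalized self-intertwining operator of the induced representation $I_P(\Pi^M_\psi)$. The relation says that this operator is the action of $u$ on $\Pi_\psi^G$. It is needed for the multiplicity formula because these operators occur in the discrete part of the trace formula.

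To state the relation one has to extend $\Pi^M_\psi$ to a disconnected group with identity component $M$. Kaletha names this as a motivation for his local Langlands conjectures for disconnected groups \cite{Kal22}. Kaletha and Mezo \cite{KM} proved those conjectures for discrete $L$-parameters over $\R$. In particular, they extend $\pi\boxtimes\rho_\pi^\vee$ canonically when $\pi$ is in the discrete series, so that the generic member is Whittaker normalized. Their work is our starting point.

For tempered parameters the identification of the $R$-group on the dual side is due to Shelstad \cite{She82}, and the action on the generic constituent to Shahidi \cite{Sha85}. For non-tempered parameters the relation is known for quasi-split classical groups, by an argument that uses the trace formula \cite{Art13,Mok15,AGIKMS}; see \cite{AAM} for the comparison with the microlocal packets. It is also known for twisted $\mathrm{GL}_N$ \cite{AGIKMS} and for inner forms of $\mathrm{GL}_N$ \cite{AKMS}. We know of no earlier result for a general real group. There the members of a packet are not explicitly known and the $\rho_\pi$ can have any dimension.

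\subsection{Main results and methods}

Fix an $\R$-pinning of $G$ and an additive character of $\R$, hence a Whittaker datum $\mf{w}$. Let $A$ be a finite group acting on $G$ by pinned automorphisms. The case $A=1$ is the one of Arthur's conjecture. Write $\tilde S_\psi$ for the centralizer of $\psi$ in $\hat G\rtimes A$.

\begin{enumerate}
\item We extend $\Pi^G_\psi$ canonically to a representation of $G(\R)\rtimes\tilde S_\psi$, where $\tilde S_\psi$ acts through $A$ (Definition \ref{dfn:packet}). The extension comes from a matching of the extensions of each irreducible representation with those of its perverse sheaf. This matching does not involve $\psi$, is compatible with the Langlands classification, and is Whittaker normalized (Proposition \ref{pro:std}).

\item Suppose that $\psi$ factors through $^LM$, and let $\tilde N_\psi$ be the normalizer of $^LM$ in $\tilde S_\psi$. Applying 1.\ to $M$ and using Arthur's normalizing factors, we obtain an operator $R_P(u,\psi)$ on $I_P(\Pi_\psi^M)$ for each $u\in\tilde N_\psi$. We prove that there is an isomorphism
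\[ \iota:I_P(\Pi_\psi^M)\to\Pi^G_\psi\quad\textrm{with}\quad\iota\circ R_P(u,\psi)=u\circ\iota \]
for all $u\in\tilde N_\psi$ (Theorem \ref{thm:main}).

\item Taking traces for $u\in\hat G$, with $\theta$ the corresponding automorphism of $M$, gives the relation in its usual form (Corollary \ref{cor:char}):
\[ \sum_{\sigma\cong\sigma\circ\theta}\<u,\tilde\sigma\>\,\mathrm{tr}\big(R_P(\theta,\tilde\sigma,\psi)I_P(\sigma,\phi)\big)=\sum_\pi\<u,\pi\>\,\mathrm{tr}\,\pi(\phi). \]
In particular, the operators attached to the identity component of $S_\psi$ are scalar on each $I_P(\sigma)$.
\end{enumerate}

This covers all quasi-split exceptional and spin groups, and all complex groups by restriction of scalars. Two matters are not treated. We do not consider inner forms that are not quasi-split. We also do not compare the extension in 1.\ with twisted endoscopic transfer, or with the extension of \cite{KM} on non-generic discrete series. It is defined microlocally, like the packets themselves. For $M$ it depends only on $(M,\theta)$ and not on $G$ or $P$, so it contains no constants that could be adjusted to make 2.\ true.

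The main difficulty is that the members of a non-tempered packet are not generic. A Whittaker functional therefore sees nothing of the operators on them. We get around this by working with the whole category of representations, on whose projective objects the Whittaker functor is faithful. The proof is local and has three steps.

First, we identify projective objects with semi-simple complexes on the space of geometric parameters, so that the Whittaker functor becomes cohomology. Such an equivalence was conjectured by Soergel \cite{Soe01} and proved by Bezrukavnikov and Vilonen \cite{BV} for quasi-split groups and regular integral infinitesimal character. We need it at every infinitesimal character and in a rigid form. We obtain this by their method, which goes back to \cite{Soe90}.

Second, we show that parabolic induction becomes the transpose of hyperbolic restriction. The intertwining operator, multiplied by Shahidi's local coefficient, becomes the ratio of two equivariant localization maps. The same ratio defines the $R$-matrices of Maulik and Okounkov \cite{MO}.

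Third, we evaluate this ratio on vanishing cycles. It is the action of $u$ times a sign, which is a quotient of Euler classes of a normal slice. Arthur's normalizing factor differs from the local coefficient by a quotient of $L$-functions at $1$. For non-tempered $\psi$ these have poles, and their quotient is again a sign. The orders of the poles are the dimensions of the weight spaces of the slice, so the two signs cancel.

Microlocal packets for disconnected groups have been used before, in \cite{AAM} for twisted general linear groups over $\R$ and in \cite{CHL} for $p$-adic groups.

\subsection{Outline of the material}

In \S\ref{sec:prelim} we collect what is needed about representations and sheaves. In \S\ref{sec:equiv} we construct the equivalence and prove that it is compatible with automorphisms and with parabolic induction. In \S\ref{sec:packets} we define the packets of disconnected groups and compute their parabolic induction in families. The intertwining relation is stated and proved in \S\ref{sec:lir}.

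\section{Representations and sheaves} \label{sec:prelim}

Let $(T,B)$ be the Borel pair of the pinning, $W$ the absolute Weyl group, $\Gamma=\mathrm{Gal}(\C/\R)$, and $^LG=\hat G\rtimes\Gamma$. We write $P=MU_P$ for a standard parabolic subgroup and $I_P$ for normalized induction. The pinning and the Whittaker datum are inherited by $M$.

\subsection{Modules and families}

A representation will be a Harish-Chandra module of finite length. For $\nu\in\mf{t}^*=\hat{\mf{t}}$, let $\mc{M}(\nu)$ be the category of representations with generalized infinitesimal character $\nu$, and $\mc{Z}(\nu)$ the completion at $\nu$ of the center of $U(\mf{g})$.

Let $K_G$ be the complexification of a maximal compact subgroup, and $F$ a finite-dimensional representation of it. By a theorem of Harish-Chandra, the isotypic components of $U(\mf{g})\otimes_{U(\mf{k}_G)}F$ are finite over the center. The completion of this module at $\nu$ is a projective pro-object of $\mc{M}(\nu)$. Let $\mc{P}(\nu)$ be the category of direct summands of such objects. Its indecomposable objects are the projective covers $\PC_\pi$ of the irreducible representations.

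A \emph{module} is a contravariant $\C$-linear functor from $\mc{P}(\nu)$ to vector spaces. Representations are the modules with finite-dimensional values. Modules whose values are finite over $\mc{Z}(\nu)$ are inverse limits of representations, and we extend exact functors to them by passing to the limit.

Put $C_M=Z(\hat M)^{\Gamma,\circ}$. Its Lie algebra $\mf{c}_M$ parameterizes the unramified twists $\sigma_v$ of a representation $\sigma$ of $M(\R)$. Let $\mc{O}_M$ be the ring of formal functions on $\mf{c}_M$ at $0$, and $\mc{K}_M$ its fraction field. We write $\sigma^\sharp=\sigma\otimes\mc{O}_M$ for the formal family of twists. The values of $I_P(\sigma^\sharp)$ are free over $\mc{O}_M$.

For a character $\chi$ of $T(\R)$ we call $I_B(\chi^\sharp)$ a \emph{deformed principal series}. It is absolutely irreducible over $\mc{K}_T$, because $I_B(\chi_v)$ is irreducible for $v$ in general position. We call $\lambda\in\mf{t}^*$ \emph{dominant} if $\<\lambda,\alpha^\vee\>\notin\Z_{\leq0}$ for all positive roots $\alpha$, and we call $\chi$ dominant if $d\chi$ is.

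\subsection{Translation and the Whittaker functor}

Let $\lambda$ be regular. If $\nu\in\lambda+X^*(T)$ lies in the closure of the chamber of $\lambda$ for the integral roots, there is a translation functor $\mc{T}=\mc{T}_\lambda^\nu$. If $\alpha$ is a simple integral root for that chamber, with reflection $s$, there is a wall-crossing functor $\Theta_s$ on $\mc{M}(\lambda)$. It is defined through a finite cover when the wall misses $\lambda+X^*(T)$. These functors are exact and have exact adjoints on both sides.

We identify $\mc{Z}=\mc{Z}(\lambda)$ with the formal functions on $\mf{t}^*$ at $\lambda$, and move $\lambda$ to the origin. Then $s$ acts on $\mc{Z}$, and $\alpha^\vee$ defines an element $h\in\mc{Z}$. The following is a standard consequence of the identity $I_P(\tau)\otimes F=I_P(\tau\otimes F)$; see \cite[Chapter 7]{Vog81}.

\begin{fct} \label{fct:trans}
Let $\tau\in\mc{M}_M(\lambda)$, with $\lambda$ regular for $G$. The following hold naturally in $\tau$.
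\begin{enumerate}
\item $\mc{T}_\lambda^\nu I_P\tau\cong I_P\mc{T}_\lambda^\nu\tau$.
\item If $\alpha$ is a root of $M$, then $\Theta_sI_P\tau\cong I_P\Theta_s\tau$.
\item If $\alpha$ is a root of $U_P$, there is an exact sequence
\[ 0\to I_P\tau\to\Theta_sI_P\tau\to I_P\mc{T}_\lambda^{s\lambda}\tau\to0. \]
If $-\alpha$ is a root of $U_P$, the outer terms are exchanged.
\end{enumerate}
\end{fct}

The element $h$ acts on this sequence in two ways: through the center of $U(\mf{g})$, and through its action on $\tau$. Call these $h_G$ and $h_M$. They are equal on $I_P\tau$ and opposite on $I_P\mc{T}_\lambda^{s\lambda}\tau$.

Let $\V(\pi)$ be the dual of the space of continuous $\mf{w}$-Whittaker functionals on the smooth globalization of $\pi$.

\begin{fct} \label{fct:whit}
\begin{enumerate}
\item The functor $\V$ is exact and has finite-dimensional values \cite{Kos78,CHM}.
\item The Jacquet integral gives a natural isomorphism $\V I_P\cong\V$. It is holomorphic in unramified twists and compatible with induction in stages \cite[Chapter 15]{Wal92}.
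\item If $\V\pi=0$ then $\V(\pi\otimes F)=0$ for finite-dimensional $F$. There are natural isomorphisms $\V\mc{T}\pi\cong\V\pi$ and $\V\Theta_s\pi\cong\mc{Z}\otimes_{\mc{Z}^s}\V\pi$, which depend only on the action of $\mf{g}$ on the globalization \cite[\S4]{Kos78}; see also \cite{Vu}.
\item If $G(\R)\to G_{\rm ad}(\R)$ is surjective, an irreducible representation whose annihilator is a minimal primitive ideal is generic \cite[\S6]{Kos78}, \cite[\S6]{Vog78}.
\end{enumerate}
\end{fct}

By (1), $\V$ is evaluation at an object of $\mc{P}(\nu)$, so it is defined on all modules. By (2), $\V I_B(\chi^\sharp)=\mc{O}_T$.

\begin{lem} \label{lem:proj}
Consider the modules
\begin{equation} \label{eq:bs}
Y=\mc{T}\,\Theta_{s_k}\cdots\Theta_{s_1}I_B(\chi^\sharp),\qquad\chi\textrm{ dominant}.
\end{equation}
\begin{enumerate}
\item They are projective, and every $\PC_\pi$ is a summand of one of them.
\item They are free over $\mc{O}_T$ and embed into finite sums of deformed principal series.
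\item A map into a sum of deformed principal series vanishes if $\V$ kills it.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Frobenius reciprocity, $\Hom(I_B(\chi^\sharp),\pi)$ is dual to the generalized $\chi^{-1}\delta_B^{1/2}$-eigenspace of $H_0(\mf{u}_B,\pi^\vee)$. Since $\chi$ is dominant, the corresponding weight space of $H_1(\mf{u}_B,\pi^\vee)$ is, for irreducible $\pi$, the first derived fiber at $B$ of the localization of $\pi^\vee$ \cite{BB81}. It vanishes because $B$ lies in the open $K_G$-orbit of the flag variety, where the localization is a vector bundle. Hence $I_B(\chi^\sharp)$ is projective, and so is $Y$. By Fact \ref{fct:trans} every deformed principal series is a quotient of some $Y$. By Casselman's theorem every irreducible representation is a quotient of a principal series.

(2) Freeness follows from Fact \ref{fct:trans}. No coroot vanishes on $\mf{c}_T$, so $h_T$ is injective on a deformed principal series. In Fact \ref{fct:trans}(3) for $P=B$, one of $h_G\pm h_T$ maps the middle term to the first and is injective on the first. Together with the projection, it embeds the middle term into the sum of the outer terms. Now induct on $k$.

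(3) A non-zero submodule of $I_B(\chi^\sharp)$ spans it over $\mc{K}_T$, so $\V$ does not kill it.
\end{proof}

\subsection{Geometric parameters}

For semi-simple $\lambda\in\hat{\mf{g}}$, let $H$ be the connected centralizer of $e^{2\pi i\lambda}$. Let $\mathsf{P}(\lambda)\subset H$ be the parabolic subgroup on whose Lie algebra $\lambda$ has non-negative eigenvalues, and $\mf{n}(\lambda)$ the nilradical of that Lie algebra. The space $X=X_G(\nu)$ of \cite[Chapter 6]{ABV} consists of the pairs $(y,\lambda+\mf{n}(\lambda))$ with $\lambda$ conjugate to $\nu$, $y\in{^LG}\smallsetminus\hat G$, and $y^2=e^{2\pi i\lambda}$. Each connected component has the form
\[ \hat G\times_KH/\mathsf{P}(\lambda),\qquad K=H^y. \]
An $L$-parameter with $\varphi(z)=z^\lambda\bar z^{\lambda'}$ on $\C^\times$ defines a point $x_\varphi$, with $y=e^{\pi i\lambda}\varphi(j)$. This identifies conjugacy classes of parameters with orbits. A character $\chi$ of $T(\R)$ has a parameter $\varphi_\chi$, and hence a point $x_\chi$.

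For equivariant complexes we put $\Hom(Y,Y')=\prod_i\Ext^i_{\hat G}(Y,Y')$. Thus we ignore shifts and complete all cohomology. The ring $\mc{Z}(\nu)$ is the cohomology of the classifying space of $\mathsf{P}(\nu)$, so it acts on every complex. Put $\V(Y)=\Hom(\C_X,Y)$.

The counterpart of $\mc{T}$ is $q_*$, for the projection $q:X(\lambda)\to X(\nu)$, which leaves $y$ unchanged. The counterpart of $\Theta_s$ is $q_s^*q_{s*}$, for the $\mathbb{P}^1$-fibration $q_s$ of type $s$. We denote them by the same symbols.

The irreducible representations of the pure inner forms of $G$ are in bijection $\pi\mapsto\IC_\pi$ with the simple equivariant perverse sheaves \cite{ABV}. Let $\mc{S}(\nu)$ be the category of finite sums of those $\IC_\pi$ for which $\pi$ belongs to the trivial form $G(\R)$. We use Vogan's duality \cite{Vog82} in the form given in \cite[Theorems 1.18 and 1.24, Chapters 16 and 17]{ABV}.

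\begin{fct} \label{fct:abv}
\begin{enumerate}
\item The support of $\IC_\pi$ is the closure of the orbit of the $L$-parameter of $\pi$. The bijection is normalized so that the $\mf{w}$-generic representations correspond to the constant sheaves on the components of $X$.
\item For dominant $\chi$ the orbit of $x_\chi$ is closed. The constant sheaf $\mc{C}_\chi$ on it corresponds to the unique irreducible quotient of $I_B(\chi)$.
\item The functors $\Theta_s$, $\mc{T}$, and their adjoints preserve the categories $\mc{S}$. Their effects on isomorphism classes in $\mc{P}$ and in $\mc{S}$ agree under $\PC_\pi\leftrightarrow\IC_\pi$.
\item At a regular infinitesimal character the bijection respects blocks and the cross action. It takes imaginary roots to real roots, and the compact ones to those that fail the parity condition.
\end{enumerate}
\end{fct}

By Lemma \ref{lem:proj}(1), each simple object of $\mc{S}(\nu)$ is therefore a summand of some $\mc{T}\Theta_{s_k}\cdots\Theta_{s_1}\mc{C}_\chi$. We define modules over $\mc{S}$ as we did over $\mc{P}$. The functors $\mc{T}$ and $\Theta_s$ act on them by composition with their left adjoints.

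\subsection{Hyperbolic restriction} \label{sub:hyp}

The space $X_M=X_M(\nu)$ is a union of components of the fixed locus of $C_M$ in $X$. Let $\hat Q$ be a parabolic subgroup with Levi factor $\hat M$ that is normalized by $^LM$. It is defined by a cocharacter of $C_M$. Let $X_Q$ be the attracting set of $X_M$ for this cocharacter, with its maps
\[ X_M\xleftarrow{\ p\ }X_Q\xrightarrow{\ i\ }X,\qquad\textrm{and put}\quad\Res_Q=p_!i^*. \]
We write $\Res_Q^\nu$ when $\nu$ has to be recorded. By Braden's theorem \cite{Bra03}, applied to approximations of the Borel construction, $\Res_Q$ preserves purity and weights. It therefore takes semi-simple complexes to semi-simple complexes. Since $p$ is a bundle of affine spaces, the trace map identifies $\Res_Q\C_X$ with $\C_{X_M}$.

Restriction to the fixed locus gives a map $\res:\Res_QY\to Y|_{X_M}$. Let $e_Q$ and $e$ be the equivariant Euler classes of the normal bundles of $X_M$ in $X_Q$ and in $X$, so that $e_Q$ divides $e$. The class $p^*e_Q$ is the class of the subvariety $X_M$. It vanishes on $X_Q\smallsetminus X_M$, so it kills the cone of $\res$. After inverting $e$ we obtain an isomorphism
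\begin{equation} \label{eq:r}
r_Q=e_Q^{-1}\res:\Res_QY\to Y|_{X_M}.
\end{equation}
For $Y=\C_X$ it is the trace map.

\begin{lem} \label{lem:res}
The functor $\Res_P$ takes $\mc{S}_G$ to $\mc{S}_M$. For a module $\tau$ over $\mc{S}_M$ put $E_P\tau=\tau\circ\Res_P$.
\begin{enumerate}
\item Fact \ref{fct:trans} and the statement about $h_G$ and $h_M$ hold with $E_P$ in place of $I_P$. Moreover $\V E_P=\V$.
\item If $\lambda$ is dominant, $\Res_P^\lambda$ has a right adjoint $\mc{S}_M\to\mc{S}_G$. Thus $E_P$ takes representable modules to representable modules.
\end{enumerate}
\end{lem}
\begin{proof}
In the fiber $H/\mathsf{P}(\lambda)$ the fixed components are the orbits of $H\cap\hat M$, and their attracting sets are the orbits of $H\cap\hat P$. The Bruhat decomposition and base change give
\[ \Res^\lambda_Pq^*\cong q^*\Res_P^\nu,\qquad\Res^\lambda_P\Theta_s\cong\Theta_s\Res^\lambda_P\quad(\alpha\textrm{ a root of }M). \]
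Let $\alpha$ be a root of $U_P$. The attracting sets for $\lambda$ and $s\lambda$ then have the same image under $q_s$. In its preimage the first is a closed section, and the second is the complementary bundle of affine lines. Hence $\Res_P^{s\lambda}\Theta_s\cong\Res_P^\lambda\Theta_s$, and there is a triangle
\[ \Res^{s\lambda}_PY\to\Res^\lambda_P\Theta_sY\to\Res^\lambda_PY\to. \]
It splits, because its terms are pure of the same weight.

The complex $\Res_P\mc{C}_\chi$ is a sum of constant sheaves on closed orbits, so it lies in $\mc{S}_M$. The formulas above give the first assertion for regular $\lambda$ by induction. The singular case follows, since a complex $Y'$ is a summand of $q_*q^*Y'$. The same formulas give (1), if we note that a cohomology class acts on $\Res_P$ through its restriction to $X_M$.

If $\lambda$ is dominant, then $\mathsf{P}(\lambda)\subset H\cap\hat P$. The latter group is $y$-stable, so its $K$-orbit in $H/(H\cap\hat P)$ is closed. It follows that $\hat G\times_{\hat P}X_P\to X$ is a closed embedding on each component. The right adjoint is smooth pull-back followed by push-forward along this map. It takes $\mc{C}_\chi$ to $\mc{C}_\chi$ and commutes with the wall-crossing functors of $M$, so it takes $\mc{S}_M$ to $\mc{S}_G$.
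\end{proof}

\section{The Whittaker normalized equivalence} \label{sec:equiv}

\subsection{Keeping track of all Whittaker data}

The functor $\V$ is faithful on $\mc{P}$. To describe its image we need the other Whittaker data too, and we package them by enlarging the group.

Let $Z_s$ be the maximal split diagonalizable subgroup of $Z(G)$, so that $X^*(Z_s)=X^*(Z(G))_\Gamma$. Choose a finite subgroup $Z_0\subset Z_s$ meeting every component, embed it into a split torus $T_0$, and put $G_1=(G\times T_0)/Z_0$. The maximal split subgroup of $Z(G_1)$ is $Z_s^\circ T_0$, which is connected. This has two consequences.

First, the map from a maximal split torus of $G_1$ to one of $G_{\rm ad}$ has connected kernel. Hence $G_1(\R)\to G_{\rm ad}(\R)$ is surjective.

Second, $\hat G_1^y$ is connected for each semi-simple $y\in{^LG_1}\smallsetminus\hat G_1$. Indeed, the fixed group of $y$ in the universal cover is connected \cite{Ste68}. So the finite group $\pi_0(\hat G_1^y)$ embeds into $\pi_1(\hat G_1)_\Gamma=X^*(Z(G_1))_\Gamma$, which has no torsion.

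Let $G^+\subset G_1(\R)$ be the preimage of the 2-torsion of the split torus $G_1/G$. Then $G_1(\R)=G^+\times T_0(\R)^\circ$, and $G(\R)$ has finite index in $G^+$. Put $T^+=T_1(\R)\cap G^+$, where $T_1=TT_0$. The 2-torsion subgroup $\Omega$ of $\ker(\hat G_1\to\hat G)$ maps onto the character group of $G^+/G(\R)$. Dually, $X^+=X_{G_1}(\nu,0)$ is a $\hat G$-equivariant $\Omega$-torsor over $X$, and the groups $K$ of its components are connected. For $Y\in\mc{P}$ and $Y\in\mc{S}$ respectively, define
\[ \V^+(Y)=\V(\mathrm{Ind}_{G(\R)}^{G^+}Y),\qquad\V^+(Y)=H^*_{\hat G}(X^+,Y). \]
In both cases $\Omega$ acts, and the invariants are $\V(Y)$.

The same choice of $(Z_0,T_0)$ serves for $M$, because the maximal split subgroup of $Z(M)$ is an extension of a torus by $Z_s$.

\subsection{Lattices}

Let $\Xi$ be the finite set of characters of $T^+$ with differential in $W\nu$, and put
\[ \mc{F}(\nu)=\Big(\prod_{\chi\in\Xi}\mc{K}_T\Big)^{W^\Gamma}. \]
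This is a product of fields on which $\Omega$ acts. A \emph{lattice} is a finite $\mc{F}\rtimes\Omega$-module together with an $\Omega$-stable subspace that generates it. A morphism of lattices is a map of modules that respects the subspaces.

On the side of representations let $\mc{A}$ be the endomorphism ring of the Whittaker functor of $G^+$. It acts on $\V I_B(\chi^\sharp)=\mc{O}_T$ for each $\chi\in\Xi$. On the dual side let $\mc{A}=H^*_{\hat G}(X^+)$, which restricts to $H^*_{C_T}(x_\chi)=\mc{O}_T$. In both cases we obtain a homomorphism $\mc{A}\to\prod_\Xi\mc{K}_T$.

\begin{pro} \label{pro:ff}
On both sides $\mc{A}$ embeds into $\mc{F}$ and has total ring of fractions $\mc{F}$. The assignment $Y\mapsto\big(\V^+Y\subset\mc{F}\otimes_{\mc{A}}\V^+Y\big)$ is a fully faithful functor from $\mc{P}$, respectively $\mc{S}$, to lattices.
\end{pro}
\begin{proof}
Morphisms in $\mc{P}$ are the $\Omega$-invariant morphisms between the induced modules. Morphisms in $\mc{S}$ are the $\Omega$-invariant morphisms between the pull-backs. We may thus work with $G^+$ and $X^+$ and forget $\Omega$.

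On the dual side each component meets $X_T^+$, and there $C_T$ is a maximal torus of $K$. The assertion about $\mc{A}$ is then the localization theorem. By \cite[\S3]{BV}, for connected $K$ equivariant cohomology is fully faithful from the semi-simple complexes in the principal block on the full flag variety to modules over the equivariant cohomology ring. The case of a partial flag variety follows, because $q^*$ extends scalars on both Hom spaces along the free extension $\mc{Z}(\nu)\to\mc{Z}(\lambda)$. The cohomology of a semi-simple complex is free over $H_K^*(\mathrm{pt})$, so $\mc{A}$-linear maps are the same as morphisms of lattices.

We turn to representations. Let $\mc{E}$ be the endomorphism ring of an additive generator of $\mc{P}$. Let $\mc{E}'$ be its localization at the non-zero-divisors in the image of $\mc{Z}(\nu)$. By Lemma \ref{lem:proj}(2), $\mc{E}$ embeds into $\mc{E}'$, and $\mc{E}'$ acts faithfully on the sum of the modules $I_B(\chi^\sharp)\otimes\mc{K}_T$. These are absolutely irreducible over $\mc{K}_T$, and $\V$ has rank one on each. Hence $\mc{E}'$ is semi-simple and $\V$ is a Morita equivalence between $\mc{E}'$ and the localization $\mc{A}'$ of $\mc{A}$, which is a subring of $\prod_\Xi\mc{K}_T$.

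The intertwining operators show that $\mc{A}'\subset\mc{F}$. Conversely, $\mc{A}'$ contains the traces of elements of the Hecke algebra of $(\mf{g},K_G)$ on the principal series. These are polynomial functions on the group of characters of $T^+$, and they separate the $W^\Gamma$-orbits by Harish-Chandra's character formula. On the finitely many relevant components, the ring of invariant polynomial functions is therefore finite and birational over the ring they generate. This persists after the flat base change to $\mc{Z}(\nu)$. Thus $\mc{A}'=\mc{F}$.

It remains to show that a map $g:Y'\to Y\otimes_{\mc{O}_T}\mc{K}_T$, with $Y$ as in \eqref{eq:bs}, has image in $Y$ as soon as $\V(g)$ has image in $\V Y$. Let $\mf{m}\subset\mc{O}_T$ be the maximal ideal. We claim that $\V$ kills no non-zero submodule of $Y/\mf{m}Y$. By adjunction and Fact \ref{fct:whit}(3), it is enough to consider an irreducible $\pi\subset I_B(\chi)$ with $\chi$ dominant. Evaluation at $1$ is a non-zero highest weight vector in the linear dual of $\pi$, of weight $-d\chi-\rho$. The Verma module of this weight is simple. So the annihilator of $\pi$ is a minimal primitive ideal, and Fact \ref{fct:whit}(4) proves the claim.

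Now $(gY'+Y)/Y$ is killed by $\V$ and embeds into $Y/dY$ for some non-zero $d\in\mc{O}_T$. The $\mf{m}$-adic filtration of $Y/dY$ is separated, and its graded pieces are sums of copies of $Y/\mf{m}Y$. By the claim, $(gY'+Y)/Y=0$.
\end{proof}

\subsection{The equivalence}

\begin{lem} \label{lem:rigid}
Let $\lambda$ be regular, and let $\kappa$ be a permutation of the simple objects of $\mc{S}(\lambda)$ whose additive extension commutes with all $\Theta_s$. Suppose that $\kappa$ fixes each $\mc{C}_\chi$ and permutes the constant sheaves on the components of $X$. Then $\kappa$ is the identity.
\end{lem}
\begin{proof}
For simple objects write $Y\to_sY'$ if $Y'$ is a summand of $\Theta_sY$ whose support has larger dimension than that of $Y$. Then $Y'$ and $\Theta_sY$ have the same support. By \cite[Lemma 3.5]{LV83}, a connected component of the relation $\to_s$ is one of the following: a point fixed by the cross action of $s$; a pair exchanged by it; a triple in which it exchanges the two members of equal dimension. Moreover $Y$ is determined by $s$, $Y'$, and its own support.

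Suppose that no arrow ends at $\IC_\pi$. Each simple root is then imaginary, complex with positive image under the involution, or real and failing the parity condition. The real roots are consequently spanned by the simple ones. By Fact \ref{fct:abv}(4), all imaginary roots of the Cartan subgroup attached to $\pi$ are compact. As $G$ is quasi-split there are none. So the orbit is closed and $\IC_\pi$ is one of the $\mc{C}_\chi$.

Induction on dimension now shows that the support of $\kappa Y$ is contained in that of $Y$. Since $\kappa$ has finite order, it preserves supports. It therefore preserves the relations $\to_s$, commutes with the cross action, and fixes the constant sheaves. The objects attached to an open orbit form an $L$-packet of $G(\R)$, and the cross action of the imaginary Weyl group is transitive on it. Hence $\kappa$ fixes all of them. Every other simple object is the source of an arrow, and descending induction finishes the proof.
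\end{proof}

\begin{thm} \label{thm:equiv}
There is an equivalence $\LL:\mc{P}(\nu)\to\mc{S}(\nu)$ together with an isomorphism of lattices $\V^+\cong\V^+\LL$. It is $\mc{Z}(\nu)$-linear, commutes with $\mc{T}$ and $\Theta_s$, and takes $\PC_\pi$ to $\IC_\pi$.
\end{thm}
\begin{proof}
We compare the essential images of the two functors of Proposition \ref{pro:ff}. For dominant $\chi$, both $I_B(\chi^\sharp)$ and $\mc{C}_\chi$ give the sum of copies of $\mc{O}_T$ indexed by the extensions of $\chi$ to $T^+$, with the permutation action of $\Omega$.

On both sides $\V^+\mc{T}=\V^+$ and $\V^+\Theta_s=\mc{Z}\otimes_{\mc{Z}^s}\V^+$, by Fact \ref{fct:whit}(3) and the projective bundle formula. The actions of $\mc{F}$ agree too. For $\mc{T}$ one restricts along the map $\mc{F}(\nu)\to\mc{F}(\lambda)$ given by $\chi\mapsto\chi e^{w(\nu-\lambda)}$, where $d\chi=w\lambda$. For $\Theta_s$, the part belonging to $\chi$ gives two summands, on which $h\otimes1=\pm1\otimes h$. They belong to $\chi$ and to $\chi e^{w(s\lambda-\lambda)}$, and the relevant factors of $\mc{F}(\lambda)$ are fraction fields of quotients of $\mc{Z}$. For representations these rules follow from Fact \ref{fct:trans} and Lemma \ref{lem:proj}(2). For sheaves they describe what $q$ and $q_s$ do to the points $x_\chi$.

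The essential images are generated from the same objects by the same operations, so they coincide. This gives $\LL$ and all its properties but the last. Since $\LL$ respects $\V$, it takes the covers of the generic representations to the constant sheaves. For regular $\nu$ the last property follows from Fact \ref{fct:abv} and Lemma \ref{lem:rigid}. For singular $\nu$ apply $q^*$, which is injective on isomorphism classes of simple objects.
\end{proof}

From now on we identify $\mc{P}$ with $\mc{S}$, and their modules with each other.

\subsection{Automorphisms} \label{sub:aut}

Any two choices of $G_1$ embed into a third. The lattices for a smaller choice are obtained from those for a larger one by taking invariants under a subgroup of $\Omega$. Hence the pair consisting of $\LL$ and the isomorphism $\V\cong\V\LL$ is independent of $G_1$. It has no automorphisms, since $\V$ is faithful.

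Let $a$ be a pinned automorphism of $G$, and let $u$ be an automorphism of $^LG$ of the form $\Ad(g)\circ a$ with $g\in\hat G$. It acts on the spaces $X$. For a module $\tau$ put $u_*\tau=\tau\circ u^*$. Both $\V(u_*\tau)$ and $\V(\tau\circ a^{-1})$ are equal to $\V\tau$.

\begin{cor} \label{cor:aut}
There is a unique natural isomorphism $\tau\circ a^{-1}\cong u_*\tau$ that is the identity on $\V$. These isomorphisms are compatible with composition. For $a=1$ they come from the equivariance isomorphisms $g^*Y\cong Y$.
\end{cor}
\begin{proof}
For $g=1$ existence is transport of structure. For $a=1$ the equivariance isomorphism is the identity on $\C_X$. Uniqueness holds on projective modules by faithfulness, hence on all modules, and it implies compatibility with composition.
\end{proof}

In particular, for irreducible $\pi$ the isomorphisms $\pi\circ a^{-1}\cong\pi$ correspond bijectively to the isomorphisms $u^*\IC_\pi\cong\IC_\pi$ of perverse sheaves.

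\subsection{Parabolic induction}

\begin{thm} \label{thm:ind}
There is a unique isomorphism of functors $I_P\cong E_P$ compatible with the isomorphisms $\V I_P\cong\V=\V E_P$.
\end{thm}
\begin{proof}
Both functors are exact, so it is enough to work on $\mc{P}_M(\nu)$. For $Y$ in this category, $I_PY$ embeds into a sum of deformed principal series. Uniqueness thus follows from Lemma \ref{lem:proj}(3). An isomorphism $I_P\cong E_P$ induces an automorphism of $\V$, that is, a unit of $H^*_{\hat M}(X_M)$. This ring acts on the identity functor. Hence any isomorphism can be corrected so that it is compatible with $\V$.

Suppose first that $\nu=\lambda$ is dominant. Then $I_PY$ is projective by Fact \ref{fct:trans}(2) and Lemma \ref{lem:proj}(1), and $E_PY$ is projective by Lemma \ref{lem:res}(2). The lattice of either one is $\V^+Y$, with scalars restricted along $\mc{F}_G\to\mc{F}_M$. For $I_P$ this follows from Fact \ref{fct:whit}(2) for $G^+$, and for $E_P$ from the trace isomorphism on $X^+$. Proposition \ref{pro:ff} gives the isomorphism.

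Next suppose that the theorem holds for a regular $\lambda$, and let $\alpha$ be a simple integral root for $\lambda$ that lies in $U_P$. We get an isomorphism $\Theta_sI_PY\cong\Theta_sE_PY$ that commutes with $h_G$ and $h_M$. By Lemma \ref{lem:proj}(2), $h_M$ is injective on $Y$. In the exact sequence of Fact \ref{fct:trans}(3), and in its analog for $E_P$, the first term is therefore the kernel of $h_G-h_M$. Passing to quotients gives $I_P\mc{T}_\lambda^{s\lambda}\cong E_P\mc{T}_\lambda^{s\lambda}$. Since $\mc{T}_\lambda^{s\lambda}$ is an equivalence, the theorem holds for $s\lambda$. Every regular weight that is dominant for $M$ is reached from a dominant weight by such steps.

Finally let $\nu$ be arbitrary, and choose a regular $\lambda$ from which it is a translate. Applying $\mc{T}$ gives isomorphisms $I_P\mc{T}Y\cong E_P\mc{T}Y$, natural in $Y\in\mc{P}_M(\lambda)$. We correct them so that they are the identity on $\V\mc{T}Y=\V Y$. By Lemma \ref{lem:proj}(3) they then commute with all maps $\mc{T}Y\to\mc{T}Y'$. Every object of $\mc{P}_M(\nu)$ is a summand of some $\mc{T}Y$, so we are done.
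\end{proof}

\section{Arthur packets of disconnected real groups} \label{sec:packets}

\subsection{Normal slices and $L$-factors} \label{sub:slice}

Let $\varphi$ be an $L$-parameter with values in $^LM$, and let $x=x_\varphi$ be given by $(y,\lambda)$. Let $\tilde S_\varphi$ be the centralizer of $\varphi$ in $\hat G\rtimes A$. It is a reductive group that contains $C_M$. The exponential map identifies $\mf{n}(-\lambda)$ with a neighborhood of $x$ in $H/\mathsf{P}(\lambda)$, equivariantly for $\tilde S_\varphi$. Choose a stable complement $N\subset\mf{n}(-\lambda)$ to the tangent space of the $K$-orbit. It is a normal slice in $X$ to the $\hat G$-orbit of $x$.

For a character $\beta$ of $C_M$, let $N_\beta\subset N$ and $V_\beta\subset\hat{\mf{g}}$ be the weight spaces. We regard $V_\beta$ as a representation of $W_\R$ through $\varphi$. The space $N_0$ is a normal slice for $M$. For $\hat Q$ as in \S\ref{sub:hyp}, let $\Sigma_Q$ be the set of weights in its unipotent radical, and put $N_Q=\bigoplus_{\beta\in\Sigma_Q}N_\beta$.

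\begin{lem} \label{lem:pole}
The dimension $m_\beta$ of $N_\beta$ is the order of the pole of $L(t,V_\beta)$ at $t=1$.
\end{lem}
\begin{proof}
The dual of $N_\beta$ is the space of vectors in $V_{-\beta}\cap\mf{n}(\lambda)$ on which $y$ acts by $-1$. We decompose $V_{-\beta}=V_\beta^\vee$ into irreducible summands $V$.

If $V=|\cdot|^b\mathrm{sgn}^\epsilon$ with $\epsilon\in\{0,1\}$, then $\lambda=b$ and $y=(-1)^\epsilon e^{\pi ib}$. So $V$ contributes exactly when $b$ is a positive integer and $b+\epsilon$ is odd. This is the condition for $L(t,V^\vee)=\Gamma_\R(t-b+\epsilon)$ to have a pole at $1$.

If $V$ has dimension two, then $y$ exchanges two eigenlines of $\lambda$, with eigenvalues $b$ and $b+k$ for an integer $k>0$. So $V$ contributes one dimension exactly when $b$ is a positive integer. This is the condition for $L(t,V^\vee)=\Gamma_\C(t-b)$ to have a pole at $1$.
\end{proof}

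Let $\mf{v}_Q$ be a $C_M$-stable complement, in the nilradical of $\mathrm{Lie}(\hat Q)$, to the stabilizer of $x$. Let $\Res_Q^N$ denote hyperbolic restriction from $N$ to $N_0$.

\begin{lem} \label{lem:prod}
Near $x$ there is a natural $C_M$-equivariant isomorphism, compatible with the maps $\res$,
\[ (\Res_QY)|_{N_0}\cong R\Gamma_c(\mf{v}_Q)\otimes\Res_Q^N(Y|_N). \]
\end{lem}
\begin{proof}
Consider the map $\mf{v}_Q\times(N_0\oplus N_Q)\to p^{-1}(N_0)$ given by $(v,n)\mapsto\exp(v)n$. It is an equivariant map over $N_0$, and it is \'etale at $x$. Both spaces are contracted onto $N_0$, so it is an isomorphism over a neighborhood of $x$. Since $Y$ is $\hat G$-equivariant, its pull-back is constant along $\mf{v}_Q$. Now apply base change.
\end{proof}

\subsection{The packets} \label{sub:packets}

Let $\psi$ be an Arthur parameter, so that $\psi(W_\R)$ is bounded. Apply \S\ref{sub:slice} to the associated $L$-parameter
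\[ \varphi_\psi(w)=\psi\big(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\big). \]
Pairing with the image under $d\psi$ of the upper nilpotent element of $\mf{sl}_2$ gives an $\tilde S_\psi$-invariant linear function $f$ on $N$. The orbit of $(x,df)$ is open in the conormal bundle to the orbit of $x$ \cite[Proposition 22.9]{ABV}. Hence the vanishing cycles $\Phi_f(Y|_N)$ vanish on a punctured neighborhood of $x$. Put
\[ \mu_\psi(Y)=H^*\big(\Phi_f(Y|_N)_x\big). \]
This is the microlocal stalk of \cite[Chapter 24]{ABV}. On perverse sheaves it is concentrated in one degree, which does not depend on $Y$. By definition, $\rho_\pi$ is the representation of $S_\psi$ on $\mu_\psi(\IC_\pi)$, and the packet of $\psi$ consists of those $\pi$ with $\rho_\pi\neq0$.

\begin{dfn} \label{dfn:packet}
Let $\Pi_\psi^G$ be the module $Y\mapsto\mu_\psi(Y)^*$. An element $u\in\tilde S_\psi$ with image $a\in A$ preserves $(x,N,f)$, so $u_*\Pi_\psi^G=\Pi_\psi^G$. We denote again by $u$ the isomorphism $\Pi_\psi^G\circ a^{-1}\to\Pi_\psi^G$ given by Corollary \ref{cor:aut}.
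\end{dfn}

Morphisms of positive degree between simple perverse sheaves act by zero on $\mu_\psi$. So $\Pi_\psi^G$ is semi-simple, and as a representation of $G(\R)\times S_\psi$ it is $\bigoplus\pi\boxtimes\rho_\pi^\vee$. By Corollary \ref{cor:aut} the operators $u$ form an action of $\tilde S_\psi$.

We next describe the normalization in classical terms. Let $\varphi$ be any $L$-parameter. After conjugation it is the twist of a bounded parameter for some $M$ by a real, strictly $P$-positive element of $\mf{c}_M$. The group $\tilde S_\varphi$ fixes this element. It therefore lies in $\hat M\rtimes A$, and its image in $A$ preserves $P$. By Lemma \ref{lem:pole} we have $N_0=N_P=0$. In particular the $\hat M$-orbit of $x$ is open in $X_M$. So the module $\Pi_\varphi^M:Y\mapsto H^*(Y_x)^*$ for $M$ is the sum of the members of the $L$-packet, and $\tilde S_\varphi$ acts on it as in Definition \ref{dfn:packet}.

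\begin{pro} \label{pro:std}
The sum of standard modules $I_P(\Pi_\varphi^M)$ is isomorphic to the module $Y\mapsto H^*(Y_x)^*$ for $G$, equivariantly for $\tilde S_\varphi$. Suppose that $\IC_\pi$ is attached to the trivial local system on the orbit of $x$. Then the tautological isomorphism $u^*\IC_\pi\cong\IC_\pi$ corresponds to the \emph{Whittaker extension} of $\pi$, the one induced by the operator on the standard module of $\pi$ that preserves its Whittaker functional.
\end{pro}
\begin{proof}
Since $N_P=0$, the fiber $p^{-1}(x)$ is an affine space inside the orbit of $x$. The trace map thus identifies $(\Res_PY)_x$ with $Y_x$. The isomorphism of Theorem \ref{thm:ind} is equivariant, by its uniqueness. This proves the first statement. The standard module of $\pi$ is the space of $S_\varphi$-invariants. The element $u$ acts trivially on the stalks at $x$ of both $\C_X$ and $\IC_\pi$, which gives the second statement.
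\end{proof}

\subsection{Induction of packets in families}

Suppose that $\psi$ factors through $^LM$. Then $C_M\subset S_\psi$. Let $\mu_\psi^\sharp(Y)$ be the $C_M$-equivariant cohomology of $\Phi_f(Y|_N)_x$. For $Y\in\mc{S}_G$ it is free over $\mc{O}_M$, with fiber $\mu_\psi(Y)$. Let $\Pi_\psi^{G,\sharp}(Y)$ be its $\mc{O}_M$-dual. Using $N_0$ we define $\mu_\psi^{M,\sharp}$ and $\Pi_\psi^{M,\sharp}$ in the same way.

\begin{lem} \label{lem:family}
There is an $\mc{O}_M$-linear isomorphism $\Pi_\psi^{M,\sharp}\cong(\Pi_\psi^M)^\sharp$ that is the identity at $v=0$.
\end{lem}
\begin{proof}
The torus $C_M$ is central in $\hat M$ and acts trivially on $X_M$. Hence $\Ext^*_{\hat M}=\Ext^*_{\hat M/C_M}\otimes H^*_{C_M}(\mathrm{pt})$ on simple objects. The elements of positive degree in the first factor act by zero on $\mu_\psi^{M,\sharp}$. Thus $\Pi_\psi^{M,\sharp}=\bigoplus\sigma'\otimes\rho_\sigma^\vee$, where $\sigma'$ has value $\mc{O}_M$ at $\PC_\sigma$ and vanishes at the other indecomposable objects. The ring $\mc{Z}_M(\nu)$ acts on $\sigma'$ by restriction of functions to $\nu+\mf{c}_M$.

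Write $M(\R)$ as the product of $M^1$, the common kernel of the unramified characters, and a central vector group. Then $\End(\PC_\sigma)=\mc{E}^1\hat\otimes\,\mc{O}_M$, where $\mc{E}^1$ is the corresponding ring for $M^1$. The module $\sigma'$ is given by a homomorphism $\mc{E}^1\to\mc{O}_M$. Its infinitesimal character for $M^1$ is constant, so this homomorphism factors through a finite-dimensional local algebra. It therefore has values in $\C$, which means that $\sigma'=\sigma^\sharp$.
\end{proof}

Let $b:\mu_\psi^\sharp(Y)\to\mu_\psi^{M,\sharp}(Y|_{X_M})$ be the restriction map. For a representation $V$ of $C_M$, write $e(V)\in\mc{O}_M$ for the product of its weights.

\begin{pro} \label{pro:micro}
There is a unique natural isomorphism $c_Q:\mu_\psi^\sharp(Y)\to\mu_\psi^{M,\sharp}(\Res_QY)$, for $Y\in\mc{S}_G$, such that over $\mc{K}_M$
\begin{equation} \label{eq:micro}
r_Q\circ c_Q=e(N_Q)^{-1}\,b.
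\end{equation}
\end{pro}
\begin{proof}
Hyperbolic restriction commutes with the vanishing cycles of an invariant function. That is, the base change map
\[ \Res_Q^N\Phi_f(Y|_N)\to\Phi_f\Res_Q^N(Y|_N) \]
is an isomorphism \cite[Theorem 3.3]{Ric19}, \cite[\S5.4]{Nak17}. By functoriality of base change it is compatible with the maps $\res$ and $b$.

The support of $\Phi_f(Y|_N)$ is $C_M$-stable and misses a punctured neighborhood of $x$. So it contains no other point of $N_Q$, and $\res$ identifies the stalk at $x$ of the left hand side with $\Phi_f(Y|_N)_x$. We obtain an isomorphism
\[ \Phi_f(Y|_N)_x\to\big(\Phi_f\Res_Q^N(Y|_N)\big)_x \]
whose composition with $\res$ is $b$.

Multiplying by the Thom class of $\mf{v}_Q$ and using Lemma \ref{lem:prod} gives an isomorphism $c_Q$ with $\res\circ\,c_Q=e(\mf{v}_Q)\,b$. The class $e_Q$ acts on $\mu_\psi^{M,\sharp}$ by its restriction to $x$, which is $e(\mf{v}_Q)e(N_Q)$. Now \eqref{eq:micro} follows from \eqref{eq:r}. It determines $c_Q$, because $r_Q$ is invertible over $\mc{K}_M$ and the target of $c_Q$ is free.
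\end{proof}

Dualizing gives an isomorphism $\iota_Q:E_Q\Pi_\psi^{M,\sharp}\to\Pi_\psi^{G,\sharp}$.

\section{The intertwining relation} \label{sec:lir}

\subsection{Statement of main result}

Let $\psi$ be an Arthur parameter for $M$. Let $u\in\tilde N_\psi$ have image $a\in A$. Then $u\in\hat M\,n_w\rtimes a$, where $n_w$ is the Tits lift of an element $w\in W^\Gamma$ that carries the simple roots of $a(M)$ to those of $M$. Let $\tilde w\in G(\R)$ be the Tits lift of $w$. The automorphism $\theta=\Ad(\tilde w)\circ a$ preserves $M$ and its pinning, and $u$ acts on $^LM$ as $\theta$ followed by conjugation by an element of $\hat M$. Definition \ref{dfn:packet} for $M$ gives an isomorphism
\[ u_M:\Pi_\psi^M\circ\theta^{-1}\to\Pi_\psi^M. \]

For a representation $\sigma$ of $M(\R)$ the integral
\[ J_P(\theta,\sigma_v)F(g)=\int_{(U_P\cap\theta U_P)(\R)\backslash U_P(\R)}F\big(a^{-1}(\tilde w^{-1}ng)\big)\,dn \]
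defines a meromorphic family of maps $I_P(\sigma_v)\circ a^{-1}\to I_P(\sigma_v\circ\theta^{-1})$. Put
\[ \hat Q=u^{-1}\hat Pu,\qquad\Sigma=\Sigma_P\smallsetminus\Sigma_Q. \]
For an $L$-parameter $\varphi$ of $M$, let $V(\varphi,v)$ be the representation of $W_\R$ on $\bigoplus_{\beta\in\Sigma}V_\beta\otimes|\cdot|^{\beta(v)}$. Arthur's normalized operator is
\begin{equation} \label{eq:norm}
R_P(\theta,\sigma_v,\psi)=\lambda_w^{-1}\,\epsilon\big(0,V(\varphi_\psi,v)\big)\,\frac{L\big(1,V(\varphi_\psi,v)\big)}{L\big(0,V(\varphi_\psi,v)\big)}\,J_P(\theta,\sigma_v).
\end{equation}
Here $\lambda_w$ is the product of Langlands constants attached to $w$. Measures and additive characters are chosen as in \cite[\S\S2.3, 2.5]{Art13} and \cite[\S1]{AGIKMS}. These conventions enter only through Fact \ref{fct:shahidi} below.

\begin{thm} \label{thm:main}
For each $\sigma$ in the packet of $\psi$, the operator \eqref{eq:norm} is holomorphic at $v=0$. Put
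\[ R_P(u,\psi)=I_P(u_M)\circ R_P(\theta,\Pi_\psi^M,\psi). \]
There is an isomorphism $\iota:I_P(\Pi_\psi^M)\to\Pi_\psi^G$ of representations of $G(\R)$ such that
\[ \iota\circ R_P(u,\psi)=u\circ\iota\qquad\textrm{for all }u\in\tilde N_\psi. \]
\end{thm}

\subsection{The geometric intertwining operator}

Let $\tau$ be a module for $M$ on which $e$ is invertible. We have $u^*\Res_P=\Res_Qu^*$, and hence $u_*E_Q\tau=E_Pu_*\tau$. The isomorphism $r_P^{-1}r_Q:\Res_Q\to\Res_P$ induces a map $E_P\tau\to E_Q\tau$. Applying $u_*$, Corollary \ref{cor:aut}, and Theorem \ref{thm:ind}, we obtain
\[ D(u,\tau):I_P(\tau)\circ a^{-1}\to I_P(\tau\circ\theta^{-1}). \]
Here $I_P$ of a localized module means the localization of the induced module. The map $D(u,\tau)$ is natural in $\tau$. It is the identity on $\V$, because $r_P$ and $r_Q$ are the trace maps on $\C_X$.

Write $\gamma(t,V)=\epsilon(t,V)L(1-t,V^\vee)/L(t,V)$. We use Shahidi's formula for the local coefficient \cite{Sha85} only for principal series, in the following form; compare \cite[\S2.5]{Art13}. The automorphism $a$ is harmless here, since it preserves Jacquet integrals.

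\begin{fct} \label{fct:shahidi}
If $\sigma$ is the principal series of $M(\R)$ induced from $\chi$, then the operator $\lambda_w^{-1}\gamma(0,V(\varphi_\chi,v))J_P(\theta,\sigma_v)$ preserves the Whittaker functionals given by the Jacquet integrals.
\end{fct}

\begin{pro} \label{pro:geo}
Let $\sigma$ be a subquotient of the principal series of $M(\R)$ induced from $\chi$. Then
\[ D(u,\sigma^\sharp\otimes\mc{K}_M)=\lambda_w^{-1}\gamma\big(0,V(\varphi_\chi,v)\big)J_P(\theta,\sigma_v). \]
\end{pro}
\begin{proof}
Let $\mc{O}'$ be the localization of $\mc{O}_T$ at the prime ideal of $\mf{c}_M$. Let $\tau$ be the deformed principal series of $M(\R)$ induced from $\chi^\sharp$, with scalars extended to $\mc{O}'$. The class $e$ acts on $\tau$ by its restriction to $x_\chi$. This is a product of weights that are non-zero on $\mf{c}_M$, so it is a unit of $\mc{O}'$. Thus $D(u,\tau)$ is defined.

The right hand side extends to a meromorphic family of operators between principal series of $G(\R)$, with $v\in\mf{c}_T$. Its poles lie on hyperplanes attached to roots outside $M$. So it too is defined on $I_P\tau$.

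Both maps are the identity on $\V$, the second by Fact \ref{fct:shahidi}. Their target embeds into an irreducible module over $\mc{K}_T$ on which $\V$ is non-zero, so they are equal. Reduce modulo the maximal ideal of $\mc{O}'$, and pass to the subquotient $\sigma^\sharp\otimes\mc{K}_M$ by naturality.
\end{proof}

Put $m=\sum_{\beta\in\Sigma}m_\beta$, where the $m_\beta$ are those of $\varphi_\psi$. Since $\psi(W_\R)$ is bounded and representations of $\mathrm{SL}_2$ are self-dual, $V_{-\beta}$ is isomorphic to the complex conjugate of $V_\beta$. By Lemma \ref{lem:pole},
\begin{equation} \label{eq:sym}
m_\beta=m_{-\beta}.
\end{equation}

\begin{pro} \label{pro:sign}
For $\sigma$ in the packet of $\psi$, the map $D(u,\sigma^\sharp\otimes\mc{K}_M)$ is defined over $\mc{O}_M$. Let $D_0(u)$ be the resulting map on $I_P(\Pi_\psi^M)$ at $v=0$, and let $\iota$ be the value of $\iota_P$ at $v=0$. Then
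\[ \iota\circ I_P(u_M)\circ D_0(u)=(-1)^m\,u\circ\iota. \]
\end{pro}
\begin{proof}
By Lemma \ref{lem:family} and naturality we may compute on $\Pi_\psi^{M,\sharp}$. Equations \eqref{eq:micro} and \eqref{eq:sym} give
\[ c_P^{-1}\,r_P^{-1}\,r_Q\,c_Q=\frac{e(N_P)}{e(N_Q)}=\prod_{\beta\in\Sigma}\frac{\beta^{m_\beta}}{(-\beta)^{m_{-\beta}}}=(-1)^m. \]
So the map $E_P\Pi_\psi^{M,\sharp}\to E_Q\Pi_\psi^{M,\sharp}$ that defines $D$ equals $(-1)^m\iota_Q^{-1}\iota_P$. In particular it is defined over $\mc{O}_M$.

The element $u$ preserves $(x,N,f)$, normalizes $C_M$, and carries $\hat Q$ to $\hat P$. It therefore carries $r_Q$ to $r_P$ and $N_Q$ to $N_P$, and it commutes with $b$. By \eqref{eq:micro} it carries $c_Q$ to $c_P$. At $v=0$ this says that the composition
\[ u_*E_Q\Pi_\psi^M=E_Pu_*\Pi_\psi^M=E_P\Pi_\psi^M\xrightarrow{\ \iota\ }\Pi_\psi^G \]
is $u_*\iota_Q$ followed by $u_*\Pi_\psi^G=\Pi_\psi^G$. By Definition \ref{dfn:packet}, the identifications $u_*\Pi_\psi^M=\Pi_\psi^M$ and $u_*\Pi_\psi^G=\Pi_\psi^G$ are the operators $u_M$ and $u$. The formula follows.
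\end{proof}

\subsection{The normalizing factor}

\begin{lem} \label{lem:gamma}
Let $\sigma$ belong to the packet of $\psi$, and suppose that it is a subquotient of the principal series induced from $\chi$. Then $\gamma(0,V(\varphi_\chi,v))=\gamma(0,V(\varphi_\psi,v))$.
\end{lem}
\begin{proof}
The support of $\IC_\sigma$ contains $x$. It also contains $x_\chi$, by Theorem \ref{thm:ind} for the Borel subgroup of $M$. So the two points lie in one component of $X_M$, on which the conjugacy classes of $y$ and $\lambda$ are constant. It is thus enough to show that the $\gamma$-factor of a semi-simple representation of $W_\R$ depends only on the eigenvalues of $\lambda$ and the eigenvalues of $y$.

Consider an irreducible two-dimensional representation. On it $\lambda$ has eigenvalues $b$ and $b+k$, and $y$ has eigenvalues $\pm e^{\pi ib}$. There are two ways to pair these eigenvalues, and each gives a sum of two characters. All three representations have the same $\gamma$-factor: this is the equality of $\gamma$-factors between a discrete series of $\mathrm{GL}_2(\R)$ and the principal series that contain it \cite[\S5]{JL}.

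We may therefore replace any representation by a sum of characters. We may also exchange the values of $y$ on two characters whose exponents differ by an integer. As $y^2=e^{2\pi i\lambda}$, such exchanges connect any two sums of characters with the given eigenvalues.
\end{proof}

\begin{lem} \label{lem:ell}
The function
\[ \ell(v)=\frac{L\big(1,V(\varphi_\psi,v)\big)}{L\big(1,V(\varphi_\psi,v)^\vee\big)}=\prod_{\beta\in\Sigma}\frac{L(1+\beta(v),V_\beta)}{L(1-\beta(v),V_{-\beta})} \]
is holomorphic at $v=0$, and $\ell(0)=(-1)^m$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:pole} we have $L(1+t,V_\beta)\sim\ell_\beta t^{-m_\beta}$ with $\ell_\beta\neq0$. By \eqref{eq:sym} the factor for $\beta$ is holomorphic at $0$, with value $(-1)^{m_\beta}\ell_\beta/\ell_{-\beta}$. The product of the $\ell_\beta/\ell_{-\beta}$ over $\Sigma$ equals $\prod_{\Sigma_P}\ell_\beta/\prod_{\Sigma_Q}\ell_\beta$. This is $1$, because $u$ centralizes $\varphi_\psi$ and carries $\Sigma_Q$ to $\Sigma_P$.
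\end{proof}

\subsection{Completion of proof}

Let $\sigma$ belong to the packet of $\psi$, and realize it as a subquotient of a principal series. Proposition \ref{pro:geo}, Lemma \ref{lem:gamma}, and the definition \eqref{eq:norm} give
\[ R_P(\theta,\sigma_v,\psi)=\ell(v)\,D(u,\sigma^\sharp\otimes\mc{K}_M). \]
By Lemma \ref{lem:ell} and Proposition \ref{pro:sign}, both factors are regular at $v=0$. Hence so is the meromorphic operator on the left. Evaluating at $v=0$ and summing over the packet, we get
\[ \iota\circ R_P(u,\psi)=(-1)^m\,\iota\circ I_P(u_M)\circ D_0(u)=u\circ\iota. \]
The isomorphism $\iota$ does not depend on $u$. This proves Theorem \ref{thm:main}. \qed

\begin{rem}
The two signs do occur. Take $G=\mathrm{GL}_4$ and $M=\mathrm{GL}_2\times\mathrm{GL}_2$, let $\sigma$ be the trivial representation, and let $u$ exchange the two factors. Then
\[ L(t,V(\varphi_\psi,0))=\Gamma_\R(t+1)\Gamma_\R(t)^2\Gamma_\R(t-1), \]
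so $m=1$. The operator normalized by the local coefficient is $-1$. Arthur's operator is $+1$, in agreement with the Gindikin--Karpelevich formula.
\end{rem}

\subsection{Consequences}

Suppose that $\sigma\cong\sigma\circ\theta$, and choose an isomorphism $\tilde\sigma(\theta):\sigma\circ\theta^{-1}\to\sigma$. Put $R_P(\theta,\tilde\sigma,\psi)=I_P(\tilde\sigma(\theta))\circ R_P(\theta,\sigma,\psi)$. On $\sigma\boxtimes\rho_\sigma^\vee$ the operator $u_M$ is the tensor product of $\tilde\sigma(\theta)$ with an operator on $\rho_\sigma^\vee$. We denote the trace of the latter by $\<u,\tilde\sigma\>$. For $u\in S_\psi$ put $\<u,\pi\>=\mathrm{tr}\,\rho_\pi^\vee(u)$.

\begin{cor} \label{cor:char}
For $u\in\tilde N_\psi\cap\hat G$ and $\phi\in\mc{C}_c^\infty(G(\R))$,
\[ \sum_{\sigma\cong\sigma\circ\theta}\<u,\tilde\sigma\>\,\mathrm{tr}\big(R_P(\theta,\tilde\sigma,\psi)I_P(\sigma,\phi)\big)=\sum_\pi\<u,\pi\>\,\mathrm{tr}\,\pi(\phi). \]
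\end{cor}
\begin{proof}
Take traces in Theorem \ref{thm:main}. The members that are moved by $\theta$ contribute nothing.
\end{proof}

The last two statements do not refer to the extension of Definition \ref{dfn:packet}.

\begin{cor}
If $u\in\tilde N_\psi\cap S_\psi^\circ$, then every member $\sigma$ of the packet for $M$ is $\theta$-stable, and $R_P(\theta,\tilde\sigma,\psi)$ is a scalar.
\end{cor}
\begin{proof}
The operator $R_P(u,\psi)$ is the identity. It therefore preserves each summand $I_P(\sigma)\otimes\rho_\sigma^\vee$, and both of its tensor factors there are scalar.
\end{proof}

Let $\sigma_0$ and $\pi_0$ be the representations of $M(\R)$ and $G(\R)$ with $L$-parameter $\varphi_\psi$ whose standard modules are $\mf{w}$-generic. The following extends to all quasi-split real groups the archimedean case of the theorem of \cite{AGIKMS} on twisted $\mathrm{GL}_N$.

\begin{cor}
The representation $\pi_0$ is a direct summand of $I_P(\sigma_0)$ of multiplicity one. Let $u\in\tilde N_\psi$, and let $\tilde\sigma_0$ be the Whittaker extension. Then $R_P(\theta,\tilde\sigma_0,\psi)$ acts on $\pi_0$ as the Whittaker extension for $a$. In particular it acts as the identity when $a=1$.
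\end{cor}
\begin{proof}
Both representations are attached to the trivial local system on the orbit of $x$. Their microlocal stalks are therefore one-dimensional, with trivial action of $u$. By Lemma \ref{lem:prod}, $\Res_P\IC_{\pi_0}$ agrees with $\IC_{\sigma_0}$ near $x$, which gives the first statement. The rest follows from Theorem \ref{thm:main} and Proposition \ref{pro:std}.
\end{proof}

\end{document}
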